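\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\MHM}{\mathrm{MHM}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
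\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The mirror of a cotangent fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a very stable vector bundle of rank $n$ on a smooth projective complex curve of genus $g\geq 2$. The Higgs fields on $E$ form a Lagrangian multisection of the Hitchin fibration. We show that its Fourier--Mukai transform extends to a vector bundle with a unitary hyperholomorphic connection on the whole moduli space of stable Higgs bundles of degree $0$. This confirms the mirror symmetry prediction of Kapustin--Witten for these branes in every rank and solves a problem of Hausel--Hitchin.
\end{abstract}

\maketitle

\section{Introduction}

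The Hitchin fibrations of Langlands dual groups are generically dual abelian fibrations \cite{HT,DP2}. The first test of this mirror symmetry was cohomological. Hausel and Pauly \cite{HP} obtained part of the predicted statement from the Prym varieties of spectral covers, and the full statement in type A is a theorem of Groechenig--Wyss--Ziegler \cite{GWZ}. The $S$-duality of Kapustin and Witten \cite{KW}, which lies behind these results, makes a further prediction involving the hyperk\"ahler metric. It says that the fibrewise Fourier--Mukai transform takes complex Lagrangian branes to \emph{hyperholomorphic} ones. For a vector bundle this means that it has a unitary connection whose curvature is of type $(1,1)$ in all complex structures. The transform is defined in one complex structure only, and its construction gives no indication of where such a connection should come from.

\bigskip

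Hausel and Hitchin \cite{HH} made the prediction precise for the upward flows of very stable Higgs bundles. They proved it for those of type $(1,\dots,1)$, where the mirror is a tensor product of exterior powers of universal bundles. In \cite[\S 8.3]{HH} they pose the problem for the most basic example, a cotangent fibre of the moduli space of stable bundles. This is the case we treat here.

\bigskip

Let $C$ be a smooth projective complex curve of genus $g\geq 2$ with canonical bundle $K$, let $c\in C$ and let $n\geq 2$. We denote by $\cM$ the moduli stack of stable Higgs bundles $(V,\theta)$ of rank $n$ and degree $0$ together with a trivialization of $\det V_c$. It is a $\mu_n$-gerbe over Hitchin's hyperk\"ahler manifold, so that vector bundles on $\cM$ are twisted vector bundles on that manifold, as in \cite{HH}. We write
$$ h:\cM\lra \cA=\bigoplus_{j=1}^n H^0(C,K^j)$$
for the Hitchin map, $\pi:X_a\to C$ for the spectral cover of $a\in\cA$, and $L_\theta$ for the sheaf on $X_a$ which corresponds to a Higgs field $\theta$ with characteristic $a$ \cite{BNR}.

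Let $E$ be a bundle of rank $n$ and arbitrary degree which is \emph{very stable}, that is, has no non-zero nilpotent Higgs field. Such bundles are stable, and a general stable bundle is very stable \cite{La2}. The characteristic polynomial
$$ h_E: T:=H^0(C,\End(E)\otimes K)\lra\cA$$
is a weighted homogeneous map between vector spaces of the same dimension and vanishes only at $0$. Hence it is finite and flat of degree
$$ m=2^{3g-3}\,3^{5g-5}\cdots n^{(2n-1)(g-1)}.$$
Let $\cA_E\subset\cA$ be the open set of those $a$ for which $X_a$ is reduced and $L_\phi$ is invertible for all $\phi\in h_E^{-1}(a)$. It contains every $a$ with $X_a$ smooth. We put $\cM_E=h^{-1}(\cA_E)$. On $T\times_\cA\cM_E$ we have the Poincar\'e line bundle
\begin{equation}\label{poincare}
\cP=\det R\Gamma(X_a,L_\phi\otimes L_\theta)\otimes\det R\Gamma(X_a,L_\theta)^{-1}.
\end{equation}
The two other factors in its usual definition are pulled back from an open subset of the vector space $T$, so they are trivial. The Fourier--Mukai transform of the cotangent fibre $T$ is the vector bundle of rank $m$
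$$ S(E):=\pr_{2*}\cP \qquad\text{on }\cM_E.$$
Finally, for an irreducible local system $\sigma$ of rank $n$ on $C$ let $\Aut_\sigma$ be its Hecke eigensheaf on the stack of rank $n$ bundles.

\begin{thm}\label{main}
For every very stable bundle $E$ there is a Hermitian vector bundle $W_E$ of rank $m$ on $\cM$ with a unitary connection which has the following properties.
\begin{enumerate}
\item The connection is hyperholomorphic.
\item In the complex structure $I$ of Higgs bundles, $W_E$ is algebraic and its restriction to $\cM_E$ is isomorphic to the Fourier--Mukai transform $S(E)$.
\item In the complex structure $J$ of local systems, the fibre of $W_E$ at $\sigma$ is the stalk of $\Aut_\sigma$ at $E\otimes K^{n-1}$.
\end{enumerate}
\end{thm}

Part (2) includes singular spectral covers, and for general $E$ it includes enough of them to determine the extension.

\begin{cor}\label{unique}
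Let $E$ be a general stable bundle. Then the complement of $j:\cM_E\hookrightarrow\cM$ has codimension at least $2$, and $j_*S(E)$ is locally free and carries a unitary hyperholomorphic connection.
\end{cor}

The trace-free Higgs bundles with trivial determinant form a hyperk\"ahler submanifold, whose general Hitchin fibres are torsors over the Prym varieties of \cite{HP}. Restricting $W_E$ to it shows that the transform of the trace-free cotangent fibre is hyperholomorphic as well.

\bigskip

The suggestion to look for the mirror in the Drinfeld--Laumon construction of $\Aut_\sigma$ is due to Hausel and Hitchin. That construction expresses a stalk of $\Aut_\sigma$ as the cohomology of an open variety with coefficients built from $\sigma$. Hodge theory extends these cohomology groups to a bundle on the twistor space of $\cM$. We have to identify this bundle in the complex structure $I$ and to show that it is pure, and the boundary of the open variety obstructs both steps. We show that the relevant one-form has a finite scheme of zeros in the interior, isomorphic to $h_E^{-1}(a)$. These zeros contribute a direct summand $S(E)$. Since the stalk has dimension $m$, nothing is left for the boundary to contribute. Purity and the positivity of the metric then follow.

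The dimension of the stalk is the only input from the geometric Langlands correspondence. It rests on \cite{FGV,Ga} and on the preprints \cite{GR,GLC}, and is stated as Theorem \ref{input}. Obtaining hyperholomorphic bundles from the cohomology of harmonic bundles goes back to the Dirac--Higgs bundle, see \cite{Hi,Bo,FH}. The relation between $\Aut_\sigma$ and the Fourier--Mukai transform for fixed $\sigma$ and varying $E$ is the subject of the programme of Donagi--Pantev \cite{DP1}, which we do not use. We do not treat very stable upward flows of the remaining types, nor Higgs bundles $(V,\theta)$ of degree not divisible by $n$.

\bigskip

Section 2 collects background, and section 3 contains the Hodge theory we need. In section 4 we construct a bundle on the twistor space. Section 5 identifies it with the Fourier--Mukai transform. In section 6 we obtain the connection and the metric and prove Corollary \ref{unique}.

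\bigskip

{\em Notation:} Direct images of complexes are derived. The symmetric group is denoted by $\fS_d$.

\section{Preliminaries}

\subsection{Changing the degree}

\begin{lem}\label{twist}
We have $S(E(c))\cong S(E)$.
\end{lem}

\begin{proof}
Passing from $E$ to $E(c)$ tensors $L_\phi$ with $\pi^*\cO(c)$. By \eqref{poincare} it therefore tensors $\cP$ with $\det \pi_*(L_\phi\otimes L_\theta)_c$. A function on $X_a$ has the same determinant on $V=\pi_*L_\theta$ as on $\pi_*\cO_{X_a}$, because $\theta$ has characteristic $a$. As in \cite[\S 3]{HP} it follows that this line is $\mathrm{Nm}(L_\phi)_c\otimes\det V_c$. The first factor comes from an open subset of $T$ and the second is trivialized.
\end{proof}

Similarly the stalks of $\Aut_\sigma$ at a bundle and at its twist by $\cO(c)$ differ by the trivialized line $\det\sigma_c$ \cite[\S 1]{FGV}. So \emph{we assume from now on that $\deg E$ is large}. In particular $H^1(C,E\otimes K^j(-2x))=0$ for all $x\in C$ and $j\geq0$. We put
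$$ d=\deg E+n(n-1)(g-1).$$

\subsection{The twistor space}\label{twistor}

Let $\cM_{\Hod}(C)\to\mathbb{A}^1$ be the stack of stable $\lambda$-connections of rank $n$ and degree $0$ with trivialized determinant at $c$. Its fibre over $0$ is $\cM$, which is connected \cite{Si2}. Its other fibres parametrize irreducible local systems. By \cite[Theorem 4.2]{Si3} the twistor space $\Tw\to\PP^1$ of $\cM$ is obtained by gluing $\cM_{\Hod}(C)$ to $\cM_{\Hod}(\overline C)$, where $\overline C$ is the conjugate curve, along $(\sigma,\lambda)\sim(\sigma,\lambda^{-1})$.

Give $(V,\theta)\in\cM$ the harmonic metric for which the trivialization of $\det V_c$ has length one. The \emph{twistor line} of this point is
$$\lambda\mapsto(V,\ \bar\partial+\lambda\theta^*,\ \lambda\partial+\theta).$$
These lines identify $\Tw$ with $\cM\times\PP^1$ differentiably. For $\lambda\in\CC^*$ let $\sigma_\lambda$ be the local system of $\partial+\bar\partial+\lambda^{-1}\theta+\lambda\theta^*$. The metric identifies $\overline{\sigma_{-1}}$ with $\sigma_1^\vee$. The values $\lambda=0,1,-1$ give the complex structures $I,J,-J$.

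We use the twistor correspondence in the following form \cite[\S 5]{KV}. Let $\cW$ be a holomorphic vector bundle on $\Tw$ which is trivial on each twistor line. Then its spaces of sections on the twistor lines form a smooth vector bundle on $\cM$ with a connection. For each $\lambda$ the $(0,1)$-part of this connection is the holomorphic structure of $\cW$ on the fibre over $\lambda$. In particular the curvature is of type $(1,1)$ for all $\lambda$. The statement is local on $\cM$, so the gerbe plays no role.

\subsection{Hecke eigensheaves}

Laumon \cite{La1} attached to $\sigma$ a shifted perverse sheaf $\cL_\sigma$ on the stack of torsion sheaves of length $d$ on $C$. It is the intermediate extension of the local system with fibre $\bigotimes_i\sigma_{x_i}$ at $\bigoplus_i\cO_{x_i}$, where the $x_i$ are distinct. We place this local system in degree $0$.

Consider the stack of rank $n$ bundles $G$ with subsheaves $0=G_0\subset G_1\subset\dots\subset G_n\subset G$ and isomorphisms $G_j/G_{j-1}\cong K^{n-j}$, such that $G/G_n$ has length $d$. Let $f_j\in H^1(C,K)=\CC$ be the class of the extension $G_{j+1}/G_{j-1}$. Take the pull-back of $\cL_\sigma$ under $G/G_n$, tensor it with $\exp(f_1+\dots+f_{n-1})$ and shift it so that it is perverse. Its direct image with proper supports to the stack of pairs $(G,\,K^{n-1}\hookrightarrow G)$ is denoted $\Aut'_\sigma$, see \cite[\S 3.1]{FGV}. Over $\CC$ this is a complex of holonomic $\mathcal{D}$-modules.

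\begin{thm}\label{input}
Let $\sigma$ be an irreducible local system of rank $n$.
\begin{enumerate}
\item \emph{(\cite{FGV,Ga})} There is a perverse Hecke eigensheaf $\Aut_\sigma$, irreducible on each component. Over the stable bundles of degree larger than a bound depending only on $g$ and $n$, its pull-back, shifted so as to be perverse, is $\Aut'_\sigma$.
\item \emph{(\cite{GR,GLC})} The characteristic cycle of $\Aut_\sigma$ is the cycle of the scheme-theoretic zero fibre of the Hitchin map.
\end{enumerate}
In particular $\Aut_\sigma$ is a shifted local system of rank $m$ near a very stable bundle.
\end{thm}

Part (2) is proved in \cite{GR}, for groups with connected centre, for the eigensheaf given by the Langlands equivalence of \cite{GLC}. By the same equivalence every eigensheaf for $\sigma$ is a multiple of that one, so it agrees with $\Aut_\sigma$. The last assertion holds because near a very stable $E$ the nilpotent cone is supported on the zero section, with multiplicity the length $m$ of $h_E^{-1}(0)$.

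\section{Cohomology along twistor lines}

Let $P$ be a smooth projective variety with a morphism to $C^d$. A $\lambda$-connection $V$ on $C$ gives by pull-back of $V^{\boxtimes d}$ a flat $\lambda$-connection $\bV$ on $P$. Let $\cK\in D^b\MHM(P)$ be a complex of mixed Hodge modules \cite{Sa2}. Take the Rees modules of its Hodge filtration, with Rees parameter $\lambda$, tensor them with $\bV$ and form the de Rham complex. We denote its hypercohomology by $R(\cK)$. This can be done for families of $V$. It gives an exact functor with the following standard properties.

\begin{enumerate}
\item[(a)] $R(\cK)$ is a perfect complex on $\cM_{\Hod}(C)$ and its formation commutes with base change, including analytic base change. Indeed Rees modules are flat over $\CC[\lambda]$, and a resolution by induced modules reduces coherence to the case of coherent $\cO$-modules on $P$.
\item[(b)] Over $\lambda\neq0$ the analytification of $R(\cK)$ is the family of complexes $R\Gamma(P,\cK\otimes\sigma^{\boxtimes d})$, formed with the underlying constructible complex. This is the de Rham comparison for $\cK$, since a family of flat connections is locally trivial on $P$.
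\item[(c)] For a morphism $\nu:Z\to P$ of smooth projective varieties we have $R(\nu_*\cK)=R(\cK)$. This follows from the definition of filtered direct images \cite[\S 2.3]{Sa1} and the projection formula.
\item[(d)] At $\lambda=0$, $R(\cK)$ is the hypercohomology of a complex $\Dol(\cK)$ with coherent cohomology, whose formation is local on $P$. Suppose that on some open set $\cK$ is the direct image of $\QQ_{U\setminus\Delta}$, where $U$ is a smooth closed subvariety and $\Delta\subset U$ has normal crossings. Then on that open set
$$\Dol(\cK)\cong(\Omega^\bullet_U(\log\Delta)\otimes\bV,\ \theta_1+\dots+\theta_d),$$
by the filtered logarithmic comparison \cite[\S 3]{Sa2}.
\end{enumerate}
Here $\theta_i$ is the Higgs field of the $i$-th factor. The $\theta_i$ commute, so we may regard $\Dol(\cK)$ as a complex on $P\times_{C^d}X_a^d$.

Complex conjugation gives a complex of mixed Hodge modules on $\overline P$ with the same underlying constructible complex, and hence a perfect complex on $\cM_{\Hod}(\overline C)$. Fix a twistor line. Restrict the two perfect complexes to its two charts and take cohomology sheaves. By (b) these glue to coherent sheaves $\cH^i(\cK)$ on $\PP^1$, and $\cH^\bullet$ is a cohomological functor.

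\begin{lem}\label{harmonic}
Let $\nu:Z\to P$ be a morphism with $Z$ smooth and projective. Then
$$\cH^i(\nu_*\QQ_Z)\cong \mathrm{Harm}^i(Z,\bV)\otimes\cO(i),$$
where $\mathrm{Harm}^i(Z,\bV)$ is the space of harmonic $i$-forms with values in $\bV$.
\end{lem}

\begin{proof}
The pull-back of $\bV$ to $Z$ is a harmonic bundle. On the first chart the cohomology is computed by $D''+\lambda D'$, where $D''=\bar\partial+\theta$ and $D'=\partial+\theta^*$. By the K\"ahler identities \cite[\S 2]{Si1} the Laplacians of these operators are proportional, so the harmonic forms give a basis for every $\lambda$. The same holds on the second chart. A harmonic form $\alpha=\sum\alpha^{p,q}$ represents in $H^i(Z,\sigma_\lambda^{\boxtimes d})$ the class of $\sum\lambda^{-p}\alpha^{p,q}$ in the first chart and that of $\sum\lambda^{q}\alpha^{p,q}$ in the second. These differ by the factor $\lambda^i$.
\end{proof}

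The Tate twist $(-1)$ tensors $\cH^i$ with $\cO(2)$, as one sees by applying the lemma to $Z\times\PP^1$.

\begin{defi}
An \emph{elementary complex of weight $w$} is a finite direct sum of complexes $\nu_*\QQ_Z(-a)[b]$ with $Z$ smooth and projective, $a\geq0$ and $2a+b=w$. We call $\cK$ \emph{geometric of weight $\leq w$} if it is an iterated extension of elementary complexes of weights $\leq w$.
\end{defi}

For any morphism $p:B\to P$ from a quasi-projective variety, $p_!\QQ_B$ is geometric of weight $\leq0$. This follows by induction on $\dim B$ from the triangles of the open inclusions $B'\subset B$ and $B'\subset Z$, where $B'$ is a smooth dense open subset and $Z$ is a smooth compactification of $B'$ over $P$.

The next statement is a form of Simpson's mixed twistor structures \cite{Si4}.

\begin{prop}\label{mixed}
Let $\cK$ be geometric of weight $\leq w$.
\begin{enumerate}
\item Each $\cH^i(\cK)$ is an iterated extension of line bundles $\cO(l)$ with $l\leq w+i$. In particular it is locally free, and its fibre at any point is the $i$-th cohomology of $R(\cK)$ at that point.
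\item There is a subbundle $\cH_-(\cK)\subset\cH^0(\cK)$ whose quotient is a sum of copies of $\cO(w)$. It is respected by all morphisms between geometric complexes of weight $\leq w$, and it vanishes if $\cK$ is elementary of weight $w$.
\end{enumerate}
\end{prop}

\begin{proof}
An elementary complex is pure, and there are no non-zero morphisms from a pure complex to one of larger weight \cite[\S 4.5]{Sa2}. So a triangle $\cK'\to\cK''\to\cK'''$ with pure ends splits whenever the weight of $\cK'$ is at least that of $\cK'''$. We can therefore rearrange the extensions into a finite tower
$$\cdots\lra\cK_{\leq w-1}\lra\cK_{\leq w}=\cK$$
whose cones $\cK_j$ are elementary of weight $j$.

In the resulting spectral sequence $\cH^i(\cK_j)$ is a sum of copies of $\cO(i+j)$, by Lemma \ref{harmonic}. The differential $d_r$ goes from the position of $\cH^i(\cK_j)$ to that of $\cH^{i+1}(\cK_{j-r})$. Thus $d_1$ is given by constant matrices, and the terms of the second page have the same form as those of the first. For $r\geq2$ the differential $d_r$ lowers the degree and so vanishes. This proves (1).

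Let $\cH_-(\cK)$ be the image of $\cH^0(\cK_{\leq w-1})$. There are no non-zero morphisms from $\cK_{\leq w-1}$ to a pure complex of weight $w$. Hence for any morphism $\cK\to\cK'$ the composite $\cK_{\leq w-1}\to\cK'$ lifts to $\cK'_{\leq w-1}$. This gives (2).
\end{proof}

\section{A vector bundle on the twistor space}

\subsection{Laumon's variety}

Let $\cU$ be the quasi-projective scheme of flags of subsheaves
$$0=F_0\subset F_1\subset\dots\subset F_n=F\subset E,\qquad F_{j+1}/F_j\cong K^{-j}.$$
The quotient $E/F$ has length $d$. The subsheaf $F_1$ defines a map $\cU\to\PP H^0(C,E)$. For a non-zero section $s$ we denote the fibre over $[s]$ by $U=U_s$, and its dimension by $N$.

The extension classes $f_1,\dots,f_{n-1}$ of the sheaves $F_{j+1}/F_{j-1}$ are sections of line bundles on $\cU$. Since $\Ext^1(K^{-j},E)=0$, both $\cU$ and $U$ are smooth over the stack of abstract flagged bundles $F_\bullet$. As $C$ is a curve, this stack is smooth over $[\mathbb{A}^1/\GG_m]^{n-1}$ by means of the $f_j$. So $\cU$ and $U$ are smooth, and $f_1\cdots f_{n-1}=0$ is a divisor $\Delta$ with simple normal crossings on each of them. On either space let $\Psi$ be the direct image of the constant sheaf $\QQ$ on the complement of $\Delta$. We put
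$$Y=\{f_1=\dots=f_{n-1}=0\}\subset U,\qquad k=\dim Y=N-n+1.$$

\begin{lem}\label{betti}
Let $\sigma$ be irreducible. Then $H^i_c(U,\cL_\sigma\otimes\Psi)$ vanishes for $i\neq N$. For $i=N$ it is the stalk of $\Aut_\sigma$ at $E\otimes K^{n-1}$ and has dimension $m$. Moreover $H^i_c(\cU\setminus U,\cL_\sigma\otimes\Psi)=0$ for $i\leq N+1$.
\end{lem}

\begin{proof}
Let $\widehat U\to U$ be the $\GG_m^{n-1}$-torsor of isomorphisms $F_{j+1}/F_j\cong K^{-j}$ for $j\geq1$. Up to shift, the stalk of $\Aut'_\sigma$ at $(E\otimes K^{n-1},s)$ is
$$R\Gamma_c\big(\widehat U,\ \cL_\sigma\otimes\exp(f_1+\dots+f_{n-1})\big).$$
By Theorem \ref{input} it has dimension $m$ and lies in degree $\dim\widehat U=N+n-1$.

The torus rescales the $f_j$ by characters which form a basis of its character lattice. For $j:\GG_m\hookrightarrow\mathbb{A}^1$ the Fourier transform exchanges $j_!\CC[1]$ and $j_*\CC[1]$. Hence integrating the exponential along the torsor gives $\Psi[1-n]$, as in \cite{La3}. This proves the first two assertions.

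The same computation applies with $s$ varying in $H^0(C,E)\setminus\{0\}$. It shows that the direct image with proper supports of $\cL_\sigma\otimes\Psi$ to $\PP H^0(C,E)$ is a local system in degree $N$. This local system is constant, and the complement of a point in projective space has $H^0_c=H^1_c=0$.
\end{proof}

\subsection{The bundle $\cW$}

Let $\Quot$ be the scheme of subsheaves $F\subset E$ of colength $d$. Let $\wt\Quot$ be the smooth projective variety of chains from $F$ to $E$ with successive quotients $\cO_{x_1},\dots,\cO_{x_d}$. The map
$$q:\wt\Quot\lra\Quot\times C^d$$
is small and birational onto its image \cite{La1}. Hence $q_*\QQ$ is the shifted intersection complex of the image, and is $\fS_d$-equivariant as a Hodge module. By smallness again, the pull-back of $\cL_\sigma$ to $\Quot$ is the $\fS_d$-invariant part of $\pr_{1*}(q_*\QQ\otimes\sigma^{\boxtimes d})$.

Embed $\cU$ as a locally closed subvariety of a projective space $P_0$ and put $P=P_0\times C^d$. For a subvariety $B\subset\cU$ let $\wt B=B\times_{\Quot}\wt\Quot$, with its natural map $p:\wt B\to P$. We define
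$$\cK_B=p_!(\Psi|_{\wt B})[N]\in D^b\MHM(P).$$
By base change $\cK_B$ is the extension by zero from $B\times C^d$ of $q_*\QQ\otimes\Psi[N]$. So it is $\fS_d$-equivariant and
\begin{equation}\label{invariants}
H^i(P,\cK_B\otimes\sigma^{\boxtimes d})^{\fS_d}=H^{N+i}_c(B,\cL_\sigma\otimes\Psi).
\end{equation}
The complex $\Psi$ is an iterated extension of the complexes $\QQ(-l)[-l]$ on the loci where $l$ given $f_j$ vanish, for $0\leq l\leq n-1$. Therefore $\cK_B$ is geometric of weight at most
$$w:=N+n-1.$$

\begin{prop}\label{bundle}
The $\fS_d$-invariant part of $R(\cK_U)$ and its analogue for $\overline C$ are vector bundles of rank $m$ in degree $0$. They glue to a holomorphic vector bundle $\cW$ on $\Tw$, whose restriction to a twistor line is $\cH^0(\cK_U)^{\fS_d}$. The bundle $\cW$ does not depend on $s$.
\end{prop}

\begin{proof}
Every point of $\Tw$ lies on a twistor line. There the direct summand $\cH^i(\cK_U)^{\fS_d}$ of $\cH^i(\cK_U)$ is locally free by Proposition \ref{mixed}. By \eqref{invariants} and Lemma \ref{betti} its rank is $m$ for $i=0$ and is $0$ otherwise. So at every point the two perfect complexes have cohomology of dimension $m$, in degree $0$ only. Hence they are vector bundles, and they glue by (b).

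In the same way $\cH^i(\cK_{\cU\setminus U})^{\fS_d}=0$ for $i\leq1$. So the invariant part of $R(\cK_{\cU\setminus U})$ lies in degrees $\geq2$. The triangle $\cK_{\cU\setminus U}\to\cK_\cU\to\cK_U$ then identifies $\cW$ on each chart with the zeroth cohomology sheaf of $R(\cK_\cU)^{\fS_d}$, which does not involve $s$.
\end{proof}

We denote by $\cW_0$ the algebraic vector bundle on $\cM$ obtained at $\lambda=0$.

\section{The Fourier--Mukai transform}

\subsection{Zeros of the Higgs field}

For $\phi\in T$ consider the section
$$\delta(\phi,s)=s\wedge\phi s\wedge\dots\wedge\phi^{n-1}s$$
of the line bundle $\det E\otimes K^{n(n-1)/2}$, which has degree $d$. Let $\cA_s$ be the set of $a\in\cA$ such that, for every $\phi\in h_E^{-1}(a)$, this section has exactly $d$ distinct zeros and $X_a\to C$ is \'etale over each of them. It is open because $h_E$ is finite. We put $T_s=h_E^{-1}(\cA_s)$ and $\cM_s=h^{-1}(\cA_s)$.

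\begin{lem}\label{cover}
We have $\cA_E=\bigcup_s\cA_s$.
\end{lem}

\begin{proof}
The sheaf $L_\phi$ is invertible exactly when every $\phi(x)$ has a cyclic vector. If $a\in\cA_s$, then at each $x$ either $s(x)$ is cyclic or the eigenvalues are distinct. Thus $\cA_s\subset\cA_E$.

Conversely let $a\in\cA_E$, and let $\phi$ be one of the finitely many points over $a$. A general $s$ is cyclic at the finitely many branch points. Near any other point $x$, the section $\delta(\phi,s)$ is a unit times the product of the coordinates of $s$ in a basis of eigenvectors. Since $H^0(C,E)\to E|_{2x}$ is surjective, a multiple zero at $x$ imposes two conditions on $s$. So for general $s$ there is no multiple zero.
\end{proof}

Fix $s$ with $\cA_s\neq\emptyset$. Let $\wt U^\circ\subset\wt U$ and $\wt Y^\circ\subset\wt Y$ be the open sets where the $x_i$ are distinct. They are \'etale over $U$ and $Y$. There is an $\fS_d$-invariant open set $P^\circ\subset P$ with preimage $\wt U^\circ$ in which $\wt U^\circ$ is embedded as a closed subvariety. So (d) applies to $\cK_U[-N]$ on $P^\circ$.

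Let $U_X$ be the scheme whose points consist of a point of $\wt U^\circ$, a characteristic $a\in\cA_s$, and points $p_i=(x_i,y_i)\in X_a$ at which $\pi$ is \'etale. Here $y_i\in K_{x_i}$. This scheme is \'etale over $\wt U^\circ\times\cA_s$, and it carries the relative one-form
$$\eta=\sum_{i=1}^d y_i\,dx_i.$$
Let $\mathrm{Crit}\subset U_X$ be the zero scheme of $\eta$, regarded as a section of $\Omega^1_U(\log\Delta)$.

Let $\wt T_s\to T_s$ be the \'etale $\fS_d$-cover which orders the zeros $x_i$ of $\delta(\phi,s)$. To a point of $\wt T_s$ we attach the subsheaves $F_j\subset E$ generated by $s,\phi s,\dots,\phi^{j-1}s$. Then $F=\bigoplus_{j=0}^{n-1}K^{-j}$, and $F$ is preserved by $\phi$ by the Cayley--Hamilton theorem. Let $y_i$ be the eigenvalue of $\phi$ on $(E/F)_{x_i}$. This defines a morphism
$$\iota:\wt T_s\lra U_X.$$
Note that $\sum p_i$ is the divisor of $s$ as a section of $L_\phi$. The next proposition is a version of Sklyanin's separation of variables \cite{Sk}.

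\begin{prop}\label{critical}
The morphism $\iota$ is an isomorphism onto an open subscheme of $\mathrm{Crit}$. Near its image, $\mathrm{Crit}$ is the subscheme defined by $f_1=\dots=f_{n-1}=0$ and $\eta|_Y=0$.
\end{prop}

\begin{proof}
We first describe the zeros of $\eta|_Y$. Since $H^1(C,K^j)=0$ for $j\geq2$, at a point of $Y$ the flag splits. Thus $F\cong\bigoplus_{j=0}^{n-1}K^{-j}$ with its Harder--Narasimhan flag, which has no infinitesimal deformations inside $F$. Put $F'=F/F_1$ and let $\rho:F\to F'$ be the projection.

The first order deformations of $F$ as a subsheaf of $E$ containing $s$ form the space $\Hom(F',E/F)$. The connecting map
$$\beta:\Hom(F',E/F)\lra\Ext^1(F',F)$$
gives the induced deformation of the pair $(F,s)$. It is surjective because $\Ext^1(F',E)=0$. The tangent space of $Y$ is $\ker\beta$. The tangent space of $U$ is the preimage of the summand $\bigoplus_{j=1}^{n-1}\Ext^1(K^{-j},K^{1-j})$, and the coordinates on this summand are the $df_j$.

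Let $\kappa_i$ be the line $\ker(F_{x_i}\to E_{x_i})$. Then $(E/F)_{x_i}=\kappa_i\otimes K^{-1}_{x_i}$. By the residue description of Serre duality, the transpose of $\beta$ is, up to sign, the restriction map
$$\Hom(F,F'\otimes K)\lra\bigoplus_i\Hom\big(\kappa_i,(F'\otimes K)_{x_i}\big).$$
A deformation $u\in\Hom(F',E/F)$ moves $x_i$, up to sign, by the tangent vector $u\rho|_{\kappa_i}\in K_{x_i}^{-1}$. Thus $\eta$ is the element $\pm(y_i\rho|_{\kappa_i})_i$ of the right hand side. It follows that $\eta|_Y=0$ if and only if there is a map $\psi:F\to F'\otimes K$, necessarily unique, with
\begin{equation}\label{eigen}
(\psi-y_i\rho)(\kappa_i)=0\qquad\text{for } i=1,\dots,d.
\end{equation}
For degree reasons $\psi$ maps $F_j$ into $(F_{j+1}/F_1)\otimes K$. The induced maps $F_j/F_{j-1}\to (F_{j+1}/F_j)\otimes K$ are scalars $b_j$, and on the tangent space of $U$ we get $\eta=\pm\sum b_j\,df_j$.

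Let $\mathrm{Crit}'$ be the open part of the zero scheme of $\eta|_Y$ on which all $b_j$ are invertible. Near one of its points complete the $f_j$ to a system of coordinates $(f_j,z_l)$ on $U$, and write $\eta=\sum\gamma_j\,df_j+\sum\gamma'_l\,dz_l$. The $\gamma_j$ are units, and the logarithmic components of $\eta$ are $\gamma_jf_j$ and $\gamma'_l$. Hence $\mathrm{Crit}'$ is an open subscheme of $\mathrm{Crit}$. It remains to show that $\iota$ is an isomorphism onto $\mathrm{Crit}'$. It does map into $\mathrm{Crit}'$, as one sees by taking $\psi=\rho\phi|_F$.

We construct the inverse. The lifts $\phi_0:F\to F\otimes K$ of $\psi$ form a torsor under
$$\Hom(F,F_1\otimes K)=\bigoplus_{l=1}^{n}H^0(C,K^l).$$
Expand $\det(t-\phi_0)$ along the first row. The $l$-th entry of that row is multiplied by $\pm b_1\cdots b_{l-1}$ times a monic polynomial of degree $n-l$ which depends only on $\psi$. So exactly one lift $\phi_0$ has characteristic $a$.

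As the $b_j$ are invertible, $\psi-y_i\rho$ is surjective at $x_i$. By \eqref{eigen} its kernel is $\kappa_i$. The determinant of $\phi_0-y_i$ at $x_i$ is then a unit times the induced map $\kappa_i\to (F_1\otimes K)_{x_i}$. This determinant vanishes because $p_i\in X_a$. Therefore $\phi_0$ preserves $\kappa_i$, with eigenvalue $y_i$. This means that $\phi_0$ extends to a Higgs field $\phi$ on $E$ which acts by $y_i$ on $(E/F)_{x_i}$. Again because the $b_j$ are invertible, $F_j$ is generated by $s,\dots,\phi^{j-1}s$. In particular the $x_i$ are the zeros of $\delta(\phi,s)$.

All these steps apply, locally on the base, to points with values in an arbitrary scheme. So they define a morphism $\mathrm{Crit}'\to\wt T_s$ inverse to $\iota$.
\end{proof}

\subsection{Identification of $\cW_0$}

\begin{prop}\label{local}
Over $\cM_s$ the complex $\Dol(\cK_U)$ has an $\fS_d$-equivariant direct summand which is a line bundle on $\wt T_s\times_\cA\cM_s$ placed in degree $0$. The invariant part of its direct image to $\cM_s$ is the whole of $\cW_0|_{\cM_s}$, and it is isomorphic to $S(E)|_{\cM_s}$.
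\end{prop}

\begin{proof}
We regard $\Dol(\cK_U)$ as a complex on the family of schemes $P\times_{C^d}X_a^d$ over $\cM_s$. Consider the open set lying over $P^\circ$ on which $\pi$ is \'etale at all $p_i$. By (d), the complex is there the Koszul complex
$$\Big(\Omega_U^\bullet(\log\Delta)\otimes\bigotimes_iL_\theta|_{p_i},\ \eta\wedge\Big)[N]\qquad\text{on } U_X\times_\cA\cM_s.$$
By Proposition \ref{critical} the section $\eta$ of a bundle of rank $N$ vanishes in codimension $N$ along the image of $\iota$, also on each fibre over $\cA_s$. Near this image the Koszul complex is therefore a resolution of the line bundle
\begin{equation}\label{line}
\Omega^N_U(\log\Delta)\otimes\bigotimes_iL_\theta|_{p_i}\qquad\text{on }\wt T_s\times_\cA\cM_s.
\end{equation}
The subset $\wt T_s\times_\cA\cM_s$ is open in the support of the cohomology of $\Dol(\cK_U)$. It is also closed, being finite over $\cM_s$. So \eqref{line} is canonically a direct summand.

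The section $s$ of $L_\phi$ gives an exact sequence
$$0\lra L_\theta\lra L_\theta\otimes L_\phi\lra\bigoplus_i(L_\theta\otimes L_\phi)|_{p_i}\lra0.$$
Comparing with \eqref{poincare}, we see that \eqref{line} descends to a line bundle on $T_s\times_\cA\cM_s$ which differs from $\cP$ by a line bundle pulled back from $T_s$. The latter is trivial. Thus $S(E)|_{\cM_s}$ is a direct summand of $\cW_0|_{\cM_s}$. Both are vector bundles of rank $m$, so the complement is zero.
\end{proof}

\begin{prop}\label{global}
We have $\cW_0|_{\cM_E}\cong S(E)$.
\end{prop}

\begin{proof}
By Lemma \ref{cover} and Propositions \ref{bundle} and \ref{local} we have such isomorphisms on the members of the open cover $(\cM_s)$. Two of them differ by an automorphism of $S(E)$ over $\cM_s\cap\cM_{s'}$.

Over the geometric generic point $a$ of $\cA$, the Hitchin fibre is a gerbe over a component of the Picard variety of $X_a$. On it $S(E)$ is the sum of the line bundles $\cP_\phi$ for $\phi\in h_E^{-1}(a)$. The $L_\phi$ are pairwise non-isomorphic because $E$ is simple. So the $\cP_\phi$ differ from each other by non-trivial algebraically trivial line bundles, and there are no non-zero maps between distinct ones. Our automorphism is therefore multiplication by a rational function $u_{ss'}$ on $T$.

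This function and its inverse preserve $\pr_{2*}\cP$, so they become regular on $T\times_\cA(\cM_s\cap\cM_{s'})$. Since $h$ is faithfully flat, $u_{ss'}$ is a unit on $T_s\cap T_{s'}$. The cocycle $(u_{ss'})$ defines a line bundle on an open subset of the vector space $T$, so it is a coboundary. After correction by units the local isomorphisms glue.
\end{proof}

\section{The hyperholomorphic connection}

We keep a section $s$ with $\cA_s\neq\emptyset$. Choose a projective compactification of $\wt Y$ over $P$. Let $Z$ be a projective resolution of the closure of $\wt Y^\circ$ in it which is an isomorphism over $\wt Y^\circ$, and let $\nu:Z\to P$ be the induced map. Then $\dim Z=k$ and $\nu^{-1}(P^\circ)=\wt Y^\circ$. The residue $\Psi\to\QQ_Y(1-n)[1-n]$, followed by the natural map $p_!\QQ_{\wt Y}\to\nu_*\QQ_Z$, gives a morphism
$$r:\cK_U\lra\nu_*\QQ_Z(1-n)[k].$$
Its target is elementary of weight $k+2(n-1)=w$.

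\begin{lem}\label{residue}
Let $(V,\theta)\in\cM_s$. Then $r$ maps the fibre of $\cW_0$ at $(V,\theta)$ injectively into $\mathbb{H}^k(Z,\Omega_Z^\bullet\otimes\bV)$. The image is annihilated by cup product with any K\"ahler class of $Z$.
\end{lem}

\begin{proof}
Over $P^\circ$ the morphism $r$ is given by the Poincar\'e residue from logarithmic forms on $U$ to forms on $Y$. We argue as in Proposition \ref{local}, using the second assertion of Proposition \ref{critical}. The Higgs complex of $Z$ has a direct summand supported on the finite scheme $\iota(\wt T_s)_a$. It is the restriction to that scheme of $\Omega^k_Y\otimes\bigotimes_iL_\theta|_{p_i}$, placed in degree $k$. The residue maps \eqref{line} isomorphically onto this summand. By Proposition \ref{local} this proves injectivity.

A K\"ahler class lies in $H^1(Z,\Omega_Z^1)$. It acts on the Higgs complex by an endomorphism of degree $2$ in the derived category of $Z\times_{C^d}X_a^d$. This endomorphism preserves our summand, whose support is disjoint from that of its complement. The summand has no hypercohomology in degree $k+2$.
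\end{proof}

\subsection{Purity}

\begin{prop}\label{pure}
The restriction of $\cW$ to every twistor line is $\cO(w)^{\oplus m}$.
\end{prop}

\begin{proof}
First take the twistor line of a point of $\cM_s$. By Proposition \ref{mixed}(2) the subbundle $\cH_-(\cK_U)$ is $\fS_d$-stable and is annihilated by $r$. So $\cH_-(\cK_U)^{\fS_d}$ is a subbundle of $\cW|_{\PP^1}$ annihilated by $r$, and the quotient is a sum of copies of $\cO(w)$. The fibre of this subbundle at $\lambda=0$ vanishes by Lemma \ref{residue}. This proves the claim for such a line.

Since $\cM$ is connected, $\cW$ has degree $mw$ on every twistor line. By Proposition \ref{mixed}(1) each of its $m$ line bundle summands there has degree at most $w$. Hence they all have degree $w$.
\end{proof}

We apply the twistor correspondence of section \ref{twistor} to $\cW\otimes\cO(-w)$. We obtain a vector bundle $W_E$ on $\cM$ with a connection $\nabla$ whose curvature is of type $(1,1)$ in all complex structures.

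\subsection{The metric}

\begin{prop}\label{metric}
The bundle $W_E$ has a positive definite Hermitian metric which is parallel for $\nabla$.
\end{prop}

\begin{proof}
Fix a K\"ahler metric on $Z$. By Lemma \ref{harmonic} the morphism $r$ attaches to every vector $u$ in a fibre of $W_E$ a harmonic $k$-form $\alpha_u$ on $Z$ with values in $\bV$. Using the harmonic metric of $\bV$ we put
$$H(u,v)=\epsilon\, i^{k}\sum_{p+q=k}(-1)^p\int_Z\langle\alpha_u^{p,q}\wedge\alpha_v^{p,q}\rangle.$$
This is a Hermitian form. By Weil's formula for the Hodge star we can choose the sign $\epsilon$, depending only on $k$, so that it is the $L^2$ product when $\alpha_u$ and $\alpha_v$ are primitive.

We show that $H$ is parallel. The forms $\alpha_u$ and $\sum(-1)^p\alpha_v^{p,q}$ represent, up to a fixed sign, the class $r(u)$ at $\lambda=1$ and the class $r(v)$ at $\lambda=-1$. Thus $H$ is a constant multiple of the composite of $r$ with the Poincar\'e pairing
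$$H^k(Z,\sigma_1^{\boxtimes d})\otimes\overline{H^k(Z,\sigma_{-1}^{\boxtimes d})}\lra\CC$$
given by $\overline{\sigma_{-1}}=\sigma_1^\vee$. Let $u$ be a local section of $W_E$ which is holomorphic for $J$, and $v$ one which is holomorphic for $-J$. By (b), $r(u)$ and $\overline{r(v)}$ are holomorphic families of cohomology classes with coefficients in $\sigma_1^{\boxtimes d}$ and its dual. So $H(u,v)$ is a $J$-holomorphic function. Such sections give local frames, and in particular $H$ is smooth. For a tangent vector $\xi$ of type $(0,1)$ with respect to $J$ we get
$$(\nabla_\xi H)(u,v)=\xi\big(H(u,v)\big)-H(\nabla_\xi u,v)-H(u,\nabla_{\bar\xi}v)=0.$$
Since $H$ is Hermitian, conjugation gives $\nabla_{\bar\xi}H=0$ as well.

A parallel form has constant signature on the connected space $\cM$. So it suffices to prove positivity at a point of $\cM_s$. There $u\mapsto\alpha_u$ is injective by Lemma \ref{residue}. The product of $\alpha_u$ with the K\"ahler form is harmonic, and by the same lemma its class vanishes. So this product is zero. As $k=\dim Z$, this says that $\alpha_u$ is primitive. Hence $H(u,u)=\|\alpha_u\|^2>0$ for $u\neq0$.
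\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Propositions \ref{pure} and \ref{metric}. Part (2) is Proposition \ref{global}. Part (3) follows from \eqref{invariants} and Lemma \ref{betti}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
If $X_a$ is not reduced, then its equation is the square of a monic polynomial of some degree $l\geq1$ times a monic polynomial of degree $n-2l$. The Hitchin base in rank $l$ has dimension $l^2(g-1)+1$. It follows that these $a$ form a subset of codimension at least $3$ in $\cA$.

In the cotangent bundle of the moduli space of stable bundles, consider the pairs $(E,\phi)$ for which the spectral cover is reduced and $L_\phi$ is not invertible. They lie over the discriminant in $\cA$. They are nowhere dense in each Hitchin fibre, because line bundles are dense among the simple torsion-free sheaves of rank one on a reduced curve with planar singularities \cite{MRV}. As the Hitchin fibres have dimension $\dim\cA$, these pairs form a subset of codimension at least $2$. For general $E$ this subset therefore meets $T$ in codimension at least $2$.

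Since $h_E$ is finite and $h$ is flat, $\cM\setminus\cM_E$ has codimension at least $2$. As $\cM$ is smooth, we conclude that $j_*S(E)\cong j_*j^*\cW_0=\cW_0$.
\end{proof}

\begin{rem}
For $n=2$ the variety $U$ is the linear system $|\det E\otimes K|$ and $Y$ is a hyperplane in it. In this case $Z$ is a smooth projective model of the variety of ordered divisors in that hyperplane, and $W_E$ is a bundle of harmonic forms on $Z$ of rank $2^{3g-3}$.
\end{rem}

\end{document}
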